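\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nu}{\mathcal{V}}
\newcommand{\Sw}{\mathcal{S}_{weak}}
\newcommand{\TV}{\operatorname{TV}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[$BV$ blow-up for an ideal gas]{Blow-up of the total variation for the Euler equations of an ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the 1-d Euler equations for an ideal polytropic gas. For adiabatic exponents $\gamma$ close to one, we construct Lipschitz initial data with constant entropy whose solution has infinite total variation after a finite time. The solution stays bounded and away from vacuum. For every $1<\gamma<(10+8\sqrt2)/21$, we also construct $BV$ data for which the total variation is infinite at all positive times. These solutions are unique among the bounded entropy solutions which stay away from vacuum and have strong traces. Consequently, for large data, existence of $BV$ solutions away from vacuum fails even locally in time. The variation is produced by sound waves trapped between two shocks and split repeatedly by a contact discontinuity. Existence relies on energy estimates, and uniqueness on the theory of $a$-contraction with shifts.
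\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Euler equations of an ideal gas in the Lagrangian coordinate,
\begin{equation}\label{euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \Big(e+\frac{u^2}2\Big)_t+(pu)_x=0,\qquad t>0,\ x\in\RR .
\end{equation}
The state $U=(v,u,S)\in\Nu=(0,\infty)\times\RR^2$ consists of the specific volume, the velocity and the entropy. For a fixed $\gamma>1$, the pressure, internal energy, temperature and sound speed are
\[
p=v^{-\gamma}\exp S,\qquad e=\frac{pv}{\gamma-1},\qquad \theta=\partial_Se,\qquad c=\sqrt{\gamma p/v}.
\]
An \emph{entropy solution} is a weak solution of \eqref{euler} such that
\begin{equation}\label{entropy}
S_t\geq0 .
\end{equation}
Both \eqref{euler} and \eqref{entropy} are understood in the sense of distributions, with the initial value included in the weak formulation. We use the trace condition of \cite{LV,CKV}.

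\begin{definition}[Strong Trace Property]
A bounded function $U$ on $(0,T)\times\RR$ has the strong trace property if, for every Lipschitz function $h$, there are bounded functions $U_\pm$ with
\[
\lim_{n\to\infty}\int_0^T\operatorname*{ess\,sup}_{0<y<1/n}|U(t,h(t)\pm y)-U_\pm(t)|\,dt=0 .
\]
\end{definition}

Let $\Sw^T$ be the set of entropy solutions on $[0,T)\times\RR$ which have this property and take values in a compact subset of $\Nu$. The trace property is automatic if $U(t,\cdot)$ has one-sided limits at every point for almost every $t$. In particular it holds if $U(t,\cdot)\in BV_{loc}$ for almost every $t$.

\vskip0.2cm
For data of small total variation, \eqref{euler} has a global $BV$ solution \cite{Glimm}. The aim of this paper is to show that this is false for large data. Our main result is the following.

\begin{theorem}\label{theo}
There exists $\gamma_1>1$ such that the following holds for every $\gamma\in(1,\gamma_1)$. There are times $0<T<T'$ and a solution $\bar U\in\Sw^{T'}$ whose initial value is Lipschitz, has constant entropy, and is constant near $-\infty$ and near $+\infty$, such that
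\[
\sup_{0\le t\le T}\TV(\bar U(t,\cdot))<\infty,\qquad\qquad \TV(\bar v(t,\cdot))=\infty\quad\text{for all }t\in(T,T').
\]
For every $T''\le T'$, $\bar U$ is the only element of $\Sw^{T''}$ with this initial value.
\end{theorem}

At time $T$ two shocks collide. The blow-up is caused by a property of the resulting Riemann problem, which we call \emph{amplifying}. It means that the Riemann solution contains two shocks, and that an explicit $2\times2$ matrix of reflection coefficients has spectral radius larger than one (Definition \ref{def:amp}).

\begin{theorem}\label{theo2}
Amplifying Riemann problems exist if and only if
\[
1<\gamma<\gamma_*=\frac{10+8\sqrt2}{21}=1.0149\ldots
\]
Let $(U_l,U_r)$ be amplifying and let $\eps>0$. There is an initial value $U^0$, equal to $U_l$ on $(-\infty,0)$ and smooth on $(0,\infty)$, with
\[
U^0(0+)=U_r,\qquad \TV(U^0;(0,\infty))\le\eps,
\]
for which the following is true. For every $T>0$ there is exactly one solution $\bar U\in\Sw^T$ with initial value $U^0$, and $\TV(\bar v(t,\cdot))=\infty$ for every $t>0$.
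\end{theorem}

So for these $BV$ data there is no entropy solution, on any time interval, which is bounded, stays away from vacuum, and has finite variation for almost every time. Both theorems also hold in Eulerian coordinates, since the change of variables is bi-Lipschitz \cite{Wagner}.

\vskip0.2cm
The theory of small $BV$ solutions is presented in \cite{Bbook}. For $2\times2$ systems, Chen, Krupa and Vasseur \cite{CKV} proved that these solutions are unique and stable among all bounded entropy solutions with strong traces. This extended the weak-strong principle of Dafermos and DiPerna \cite{Daf,DiP}. Their perturbations may be large, but the reference solution has to be $BV$. This leads to a basic question: do large $BV$ data have $BV$ solutions?

Global $BV$ solutions are known to exist for isothermal flow \cite{Nishida}, and for \eqref{euler} when $\gamma-1$ is small compared to the inverse of the variation of the data \cite{Liu}. Our data depend on $\gamma$ and lie outside that regime. In the other direction, Joly, M\'etivier and Rauch \cite{JMR} found arbitrarily large amplification of the variation for some $3\times3$ systems. Jenssen \cite{Jenssen} found blow-up in finite time for a system with no strictly convex entropy; see the discussion of the problem in \cite[Section 4]{Bsurvey}. For the $p$-system, Bressan, Chen and Zhang \cite{BCZ} obtained blow-up for approximate solutions, and Krupa \cite{KrupaBV} obtained it by convex integration for Liu-admissible weak solutions. Theorems \ref{theo} and \ref{theo2} concern exact entropy solutions for the ideal gas law, and these solutions are unique in $\Sw^T$.

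\vskip0.2cm
The closest earlier work is that of Schochet \cite{Schochet}. He proved local existence for large $BV$ data under a condition which bounds the amplification of weak waves at each large jump; see also \cite{BC,Lewicka}. Definition \ref{def:amp} is the strict violation of that condition for two shocks and a contact. To our knowledge, the observation that the condition can fail for $\gamma$ near one also goes back to \cite{Schochet,Lewicka}. Its failure does not by itself give an instability. The condition involves absolute values of reflection coefficients, and the linearized problem, which keeps their signs, is stable. We show that the nonlinear equations destroy the cancellations between reflected waves, and that this can be repeated at infinitely many scales. A related effect, for the $C^1$ stability of boundary feedback systems, was discovered by Coron and Nguyen \cite{CN}.

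\vskip0.2cm
Two limitations should be stated. First, the mechanism is absent when $\gamma\ge\gamma_*$, so we do not settle the large data problem for $\gamma=7/5$ or $\gamma=5/3$. Second, uniqueness is proved only in $\Sw^T$. For some systems, uniqueness is known to fail when the trace property is dropped \cite{KrupaTrace}.

\vskip0.2cm
Section \ref{sec:prelim} contains preliminaries on shocks and reflection coefficients. Section \ref{sec:idea} explains the mechanism, states three propositions, and deduces the two theorems from them. The propositions are proved in Sections \ref{sec:energy}, \ref{sec:shift} and \ref{sec:amp}. The appendix contains the computations involving $\gamma$.

\section{Preliminaries}\label{sec:prelim}

We recall the shock relations, see \cite{Smoller}. A discontinuity with nonzero speed $\pm\sigma$ satisfies \eqref{euler} and \eqref{entropy} exactly when the pressure $p$ behind it exceeds the pressure $p_0$ of the state $U_0$ ahead of it, and
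\begin{equation}\label{hug}
\sigma^2=\frac{(\gamma+1)p+(\gamma-1)p_0}{2v_0},\qquad u=u_0\pm\frac{p-p_0}\sigma,\qquad
\frac v{v_0}=\frac{(\gamma-1)p+(\gamma+1)p_0}{(\gamma+1)p+(\gamma-1)p_0}.
\end{equation}
The shock is called forward or backward according to the sign. Along this curve $dS/dp>0$ and $c(U_0)<\sigma<c(U)$. With $c=c(U)$, we define
\begin{equation}\label{coef}
M=\frac\sigma c,\qquad \Lambda=\frac{1+M}{1-M},\qquad k=c\,\frac{d}{dp}\Big(\frac{p-p_0}\sigma\Big),\qquad R=\frac{1-k}{1+k}.
\end{equation}
Then $\Lambda>1$, $k>0$ and $|R|<1$. A weak pressure wave which overtakes the shock is reflected with the factor $R$.

\vskip0.2cm
Consider a Riemann problem $(U_l,U_r)$ solved by a backward shock $x=-\sigma_lt$, a contact $x=0$, and a forward shock $x=\sigma_rt$. The middle states $U_l^*,U_r^*$ have the same pressure $p_*$ and velocity $u_*$. We denote their sound speeds by $c_l,c_r$, and the quantities \eqref{coef} of the two shocks by $M_i,\Lambda_i,k_i,R_i$ for $i\in\{l,r\}$.

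Suppose that weak pressure waves $I=(I_l,I_r)$ reach the contact from its two sides. By continuity of $p$ and $u$, the outgoing waves are $O=\mathbf CI$, where
\[
\mathbf C=\begin{pmatrix}\varrho&1-\varrho\\1+\varrho&-\varrho\end{pmatrix},\qquad \varrho=\frac{c_r-c_l}{c_r+c_l}.
\]

\begin{definition}\label{def:amp}
A Riemann problem with two shocks is \emph{amplifying} if the matrix $\mathbf M$ with entries $\mathbf M_{ij}=|\mathbf C_{ij}||R_j|$ has spectral radius larger than one.
\end{definition}

This is an open condition. By monotonicity of the spectral radius of nonnegative matrices,
\begin{equation}\label{radius}
\min_i|R_i|\ \le\ \frac{\text{spectral radius of }\mathbf M}{|\varrho|+\sqrt{1-\varrho^2}}\ \le\ \max_i|R_i| .
\end{equation}
If $\varrho$, $R_l$ or $R_r$ vanishes, the spectral radius is less than one. So in the amplifying case all entries of $\mathbf M$ are positive. The next lemma is proved in the appendix.

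\begin{lemma}\label{lem:gamma}
\textup{(i)} Amplifying Riemann problems exist if and only if $\gamma<\gamma_*$.

\textup{(ii)} For $\gamma$ close enough to one, there are a state $U_m$ with $u_m=0$ and an amplifying pair $(U_l,U_r)$ such that $(U_l,U_m)$ is a forward shock, $(U_m,U_r)$ is a backward shock, and
\begin{equation}\label{strong}
|u_i|>\int_{p_m}^{p_i}\frac{dp}{c(p,S_m)},\qquad i=l,r.
\end{equation}
\end{lemma}

We also need a classical fact on monotone isentropic flows, in which $x$ is used as the evolution variable. Fix the entropy, and set $H(p)=\int_0^p dp/c$ and $J_\pm=u\pm H(p)$. For Lipschitz solutions, \eqref{euler} is equivalent to
\begin{equation}\label{side}
\partial_xJ_\pm\pm c^{-1}\partial_tJ_\pm=0 .
\end{equation}

\begin{lemma}\label{lem:side}
Let $J^0_\pm$ be bounded, Lipschitz, nonincreasing functions of $t\in\RR$ with $\inf(J_+^0-J_-^0)>0$. Then \eqref{side} has a Lipschitz solution in $\{x\ge x_1\}$ with these values on $x=x_1$. It is bounded and away from vacuum, and $J_\pm$ are nonincreasing in $t$ and monotone in $x$.
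\end{lemma}

\begin{proof}
By mollification we may assume that the data are smooth. At each point $J_+=J^0_+(t')$ and $J_-=J_-^0(t'')$ with $t'\le t''$. Hence $J_+-J_-\ge\inf(J_+^0-J_-^0)$. Since $c$ is an increasing function of $J_+-J_-$, the functions $b_\pm=-\partial_tJ_\pm$ satisfy
\[
(\partial_x\pm c^{-1}\partial_t)b_\pm=-g\,(b_\pm-b_\mp)\,b_\pm
\]
with $g>0$. So they stay nonnegative and below the initial supremum of $\max(b_+,b_-)$. The local solution therefore extends to all $x\geq x_1$.
\end{proof}

\section{Trapped waves and weighted relative entropy}\label{sec:idea}

A sound wave leaving the contact at time $t$ on the side $i$ is reflected by the shock, and returns at time $\Lambda_it$. The contact splits it in two, and the process starts again. After $n$ round trips there are about $2^n$ echoes, and the sum of their strengths grows like $\mathbf M^n$. In the linearized problem, echoes which made the same trips in a different order arrive at the same time, and they mostly cancel.

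In the nonlinear problem, a smooth wave of size $a$ changes the travel times by amounts of order $a$, and these depend on the order of the trips. We send in many thin compression waves of total strength $a$. Each has a width much smaller than $a$, but a slope too small to form a shock. Their echoes are then separated. Every echo which meets a shock leaves a variation of the entropy behind it, and the entropy is frozen in the gas. So the variation created at different scales adds up.

\vskip0.2cm
Fix an amplifying pair $(U_l,U_r)$. For small $\pi\ge0$, let $W(\pi)$ be the state with entropy $S_r$ and pressure $p_r+\pi$ on the backward simple wave curve $du=-dp/c$ through $U_r$. Its sound speed $c^+(\pi)$ is increasing in $\pi$. We consider the initial values
\begin{equation}\label{data}
U^0(x)=U_l\quad\text{for }x<0,\qquad U^0(x)=W(\phi(x))\quad\text{for }x>0 .
\end{equation}
Here $\phi$ is a \emph{profile}: a smooth, bounded, nonnegative, nondecreasing function on $(0,\infty)$, whose derivative is supported in a union of disjoint compact intervals which can accumulate only at $0$. A profile which is constant near $0$ and near $\infty$ is called a \emph{block}. The associated simple wave is
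\begin{equation}\label{simple}
U^+\big(t,x_0-c^+(\phi(x_0))t\big)=W(\phi(x_0)),\qquad x_0>0 .
\end{equation}

Fix $\nu\in(0,1]$ such that $R_i^2\Lambda_i^\nu<1$ for $i=l,r$. For $n=1,2$ we set
\[
N_n(t)^2=\int_0^\infty\min\Big(\frac xt,\frac tx\Big)^{\nu/2}\sum_{j=1}^n|x^j\phi^{(j)}(x)|^2\,\frac{dx}x,\qquad\omega=(N_1N_2)^{1/2}.
\]
From this definition and the Sobolev inequality,
\begin{equation}\label{omega}
N_1\le\omega,\qquad |x\phi'(x)|\le C\omega(x),\qquad\omega(s)\le\max\Big(\frac st,\frac ts\Big)^{\nu/4}\omega(t).
\end{equation}
When $\omega$ is small, \eqref{simple} thus defines a smooth solution in $\{t\ge0,\ x>0\}$.

The first proposition gives a solution with no new shocks. Only the product $N_1N_2$ has to be small, which is essential below.

\begin{proposition}\label{prop:exist}
There exist $\eps_0,C>0$ such that the following is true. Let $\phi$ be a profile with $\sup\phi+\sup\omega\le\eps_0$ and $\omega(t)\to0$ as $t\to0$. Then \eqref{data} has a solution $\bar U$, which belongs to $\Sw^T$ for all $T$, with two shocks $x=-y_l(t)$ and $x=y_r(t)$. It equals $U_l$ on their left and $U^+$ on their right. Between them, $\bar S$ depends only on $x$, the functions $\bar p,\bar u$ are locally Lipschitz, and on the side $i$ of the contact
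\begin{equation}\label{bounds}
|\bar U-U_i^*|\le C\eps_0,\qquad t|\nabla(\bar p,\bar u)|\le C\omega(t),\qquad|x\bar S'(x)|\le C\omega(|x|).
\end{equation}
If $\phi$ is a block, $\bar U$ is smooth up to the boundary in each of the four regions.
\end{proposition}

The second proposition is a weak-strong stability result. We decrease $\eps_0$ if necessary.

\begin{proposition}\label{prop:stab}
For every compact $K\subset\Nu$ there is $\hat\lambda$ such that the following is true. Let $\bar U$ be as in Proposition \ref{prop:exist}, let $U\in\Sw^T$ take values in $K$, and for $L\ge2\hat\lambda T$ set $\Delta=\{0<t<T,\ |x|<L-\hat\lambda t\}$.

\textup{(i)} If the initial values of $U$ and $\bar U$ agree on $(-L,L)$, then $U=\bar U$ in $\Delta$.

\textup{(ii)} If $\phi$ is a fixed block, then $\|U-\bar U\|_{L^2(\Delta)}\to0$ as $\|U(0)-\bar U(0)\|_{L^2(-L,L)}\to0$.
\end{proposition}

Our main proposition says that a small block can produce an arbitrarily large multiple of its own variation. We call $\sup N_1\cdot\sup N_2$ the \emph{size} of a block.

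\begin{proposition}\label{main_prop}
Let $0<b<\eps_0/2$ be such that $(U_l,W(b))$ is amplifying, and let $A>0$. There are $L>1$ and blocks $\phi_a$, defined for small $a>0$ and equal to $b$ near $0$, whose sizes and total variations are positive and tend to zero with $a$, such that the corresponding solutions satisfy
\[
\TV\big(\bar S_a;(-L,-1/L)\big)\ge A\,\TV(\phi_a).
\]
\end{proposition}

We end this section by deducing the theorems.

\begin{proof}[Proof of Theorem \ref{theo2}]
The first statement is Lemma \ref{lem:gamma} (i). Take $b_0<\eps_0/2$ so small that $\TV(W;[0,b_0])\le\eps$ and that $(U_l,W(b))$ is amplifying for $0\le b\le b_0$. For $m\geq0$ let $\mathcal I_m=[2^{-m-1}b_0,2^{-m}b_0]$.

Apply Proposition \ref{main_prop} with $A=2^m$ at each interior point $b$ of $\mathcal I_m$. The ranges of the blocks so obtained form a Vitali cover. We can therefore select finitely many of them, with disjoint ranges contained in $\mathcal I_m$ and covering at least half of it. We call these blocks \emph{active}. We divide the rest of $\mathcal I_m$ into finitely many short intervals, and take for each of them a block with that range, obtained by scaling a fixed smooth step. All these blocks can be chosen with size at most $2^{-m}(\eps_0/4)^2$.

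List the blocks for all $m$ as $\phi_1,\phi_2,\dots$, in decreasing order of their ranges. For a rapidly decreasing sequence $\ell_j$, define the profile $\phi$ by
\[
\phi(0+)=0,\qquad\phi'(x)=\sum_j\ell_j^{-1}\phi_j'(x/\ell_j).
\]
Each of the conditions that we impose on the $\ell_j$ holds as soon as every $\ell_{j}$ is small enough in terms of $\ell_1,\dots,\ell_{j-1}$.

Let $N_{n,j}$ be the functions associated with $\phi_j$. They tend to zero at $0$ and at $\infty$, and
\[
\omega(t)^4=\sum_{j,j'}N_{1,j}(t/\ell_j)^2\,N_{2,j'}(t/\ell_{j'})^2 .
\]
Put $\delta_j=2^{-j}(\eps_0/4)^4$. We require that the off-diagonal terms whose larger index is $j$ have sum at most $\delta_j$. We also require that the sets where the $j$-th diagonal term exceeds $\delta_j$ are disjoint. Then $\omega\le\eps_0/2$, and $\omega(t)\to0$ as $t\to0$ because the sizes tend to zero. Proposition \ref{prop:exist} gives a solution $\bar U$, and Proposition \ref{prop:stab} (i) shows that it is unique.

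Let $\phi_j$ be active, with solution $\bar U_j$ and length $L_j$. The function $\bar U(\ell_jt,\ell_jx)$ is an entropy solution with strong traces and with values in a fixed compact set. Its initial value agrees with that of $\bar U_j$ on $(-\infty,0)$, and on an interval which exhausts $(0,\infty)$ as $\ell_{j+1}/\ell_j$ and $\ell_j/\ell_{j-1}$ tend to zero. We apply Proposition \ref{prop:stab} (ii) for times so large that $(-L_j,0)$ lies between the shocks of both solutions. It shows that $\bar S(\ell_j\,\cdot)$ is as close as we like to $\bar S_j$ in $L^2(-L_j,0)$. By lower semicontinuity of the variation, we may require
\[
\TV\big(\bar S;(-\ell_jL_j,-\ell_j/L_j)\big)\ge2^{m-1}\TV(\phi_j),
\]
where $\mathcal I_m$ contains the range of $\phi_j$. We may also require that these intervals are disjoint and shrink to $0$.

For every $m$, the active blocks in $\mathcal I_m$ contribute at least $2^{m-2}|\mathcal I_m|=b_0/8$. So $\bar S$ has infinite variation on $(-y_l(t),0)$ for every $t>0$. Since $\bar p(t,\cdot)$ is Lipschitz there, $\bar v(t,\cdot)$ has infinite variation too.
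\end{proof}

\begin{proof}[Proof of Main Theorem (Theorem \ref{theo})]
Take $U_l,U_m,U_r$ from Lemma \ref{lem:gamma} (ii). We place the collision at $(t,x)=(0,0)$ and the initial time at $t=-2$. Let the two incoming shocks be $x=x_lt$ and $x=-x_rt$ for $-1<t<0$, with the state $U_m$ between them. Let $\phi$ be the profile just constructed. After a dilation, it is constant on $[x_r/2,\infty)$.

\vskip0.1cm
\noindent\emph{The strip $-x_l<x<x_r$.} For $t<-1$ we take $\bar U=U_m$. For $-1<t<0$ we take $U_l$ behind the left shock. Behind the right shock we take $U_r$ up to the line $x=-c^+(0)t$, followed by the simple wave \eqref{simple}. This is possible because $c^+(0)>x_r$. Since $c^+\circ\phi$ is nondecreasing, the characteristics in \eqref{simple} do not meet for $t<0$, and $|\nabla U^+|\le C/|t|$. For $t>0$ we take the solution of Theorem \ref{theo2}, until one of its shocks reaches the boundary of the strip.

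\vskip0.1cm
\noindent\emph{The region $x>x_r$.} Here we take $S=S_m$, and we prescribe on $x=x_r$ the values of $p$ and $u$ from inside the strip. The invariants $J_\pm$ on this line are constant for $t<-1$. At $t=-1$ both jump down; for $J_+$ this follows from \eqref{strong}. They are then constant for a while. After that they are Lipschitz, and they are constant again from some negative time on. As $\pi$ increases,
\[
dJ_\pm=\Big(-\frac1{c(p,S_r)}\pm\frac1{c(p,S_m)}\Big)d\pi\le0,
\]
because $S_r>S_m$. So both invariants are nonincreasing in $t$.

We resolve the jump by two waves centered at $(-1,x_r)$: an incoming compression for $t<-1$, and an outgoing rarefaction for $t>-1$. Together with Lemma \ref{lem:side} for the later part of the data, this gives a solution in a thin strip $x_r<x\le x_1$. We continue it to $x>x_1$ by Lemma \ref{lem:side}. For $t>-1$, the line $x=x_r$ is a contact discontinuity. The region $x<-x_l$ is treated in the same way.

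\vskip0.1cm
We obtain an entropy solution with one-sided limits everywhere. At $t=-2$ it is Lipschitz, has entropy $S_m$, and is constant for large $|x|$. For $t\le0$ its variation is bounded, by the monotonicity of $\phi$ and of $J_\pm$. For $t>0$ its variation is infinite.

Suppose that another solution, with strong traces and values in a compact set, agrees with $\bar U$ up to a time $t_0$. Then it is an entropy solution for $t\geq t_0$ with initial value $\bar U(t_0)$. Near each point $(t_0,x)$ the two solutions agree for a short time. This follows from Proposition \ref{prop:stab} (i) at the point $(0,0)$, and from Lemma \ref{lem:local} below at all other points. Since $\bar U$ is constant for large $|x|$, the short time is uniform in $x$. Hence the solutions agree as long as both are defined.
\end{proof}

\section{Energy estimates between the shocks}\label{sec:energy}

This section proves Proposition \ref{prop:exist}. Estimates in $BV$ or in $C^1$ are governed by $\mathbf M$, so they are not available. Estimates in $L^2$ need only $|R_i|<1$, because the contact conserves the acoustic energy. Weighted $H^2$ energies of this kind are standard for dissipative boundary conditions, see \cite{CBN}.

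Between the shocks, $S=S(x)$ and
\begin{equation}\label{acoustic}
\kappa p_t+u_x=0,\qquad u_t+p_x=0,\qquad\kappa=c(p,S)^{-2},
\end{equation}
with $p,u$ continuous at $x=0$. On $x=y_r(t)$, the relations \eqref{hug} express $u$, $S$ and $\dot y_r$ as smooth functions of $p$ and of
\[
\pi(t)=\phi(x_0(t)),\qquad\text{where}\quad y_r(t)=x_0-c^+(\phi(x_0))t .
\]
We write $u=F_r(p,\pi)$. On the other shock $u=F_l(p)$. At the Riemann solution,
\begin{equation}\label{F}
c_r\partial_pF_r=k_r,\qquad c_lF_l'=-k_l,\qquad\partial_\pi F_r<0 .
\end{equation}
The last inequality holds because $u_0$ and $v_0$ decrease with $\pi$, while $p_0$ increases.

\vskip0.2cm
Assume first that $\phi$ is a block. For small times the solution between the shocks is a Riemann solution. By the classical theory of such free boundary problems \cite{LiYu}, the piecewise smooth solution continues as long as its $C^1$ norm is bounded and its states stay close to those of the Riemann solution. We assume on $(0,T]$ that
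\begin{equation}\label{boot}
|p-p_*|+|u-u_*|+t|\nabla(p,u)|\le\delta,
\end{equation}
where $\delta$ is small and $\eps_0\le\delta$, and we improve this bound. Under \eqref{boot}, $\dot y_i=\sigma_i+O(\delta)$, and $x_0(t)/t$ and $\dot x_0$ are bounded above and below. Differentiating the relations on the shocks gives
\begin{equation}\label{pi}
|\dot\pi|\le C|\phi'(x_0)|,\qquad|\ddot\pi|\le C\big(|\phi''(x_0)|+|\phi'(x_0)|/t\big),\qquad|xS'(x)|\le C\delta .
\end{equation}
In particular $|\kappa_t|\le C\delta/t$ and $|\kappa_x|\le C\delta/|x|$.

\vskip0.2cm
\noindent\emph{The interior terms.} For $n=1,2$, the pair $(P,Q)=\partial_t^n(p,u)$ is continuous at $x=0$ and solves
\[
\kappa P_t+Q_x=g_n,\qquad Q_t+P_x=0,
\]
with $|g_1|\le C\delta|P|/t$ and $|g_2|\le C\delta(|P|/t+|p_t|/t^2)$. With $\mathsf e=(\kappa P^2+Q^2)/2$ we have
\begin{align*}
\mathsf e_t+(PQ)_x&=g_nP+\tfrac12\kappa_tP^2,\\
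(\kappa PQ)_t+\mathsf e_x&=g_nQ+\kappa_tPQ+\tfrac12\kappa_xP^2 .
\end{align*}
Let $\beta=2n-1+\nu$. On the side $i$ put $m_\pm=(t\mp x/c_i)^\beta$. These weights are comparable to $t^\beta$ between the shocks. We multiply the first identity by $\mathsf A=(m_++m_-)/2$ and the second by $\mathsf B=c_i(m_+-m_-)/2$, and add them. Note that
\[
\mathsf A_t+\mathsf B_x=0,\qquad c_i^{-2}\mathsf B_t+\mathsf A_x=0,\qquad|\mathsf B|\le C|x|t^{\beta-1}.
\]
Hence the density $\mathsf d=\mathsf A\mathsf e+\mathsf B\kappa PQ$ and the flux $\mathsf j=\mathsf APQ+\mathsf B\mathsf e$ satisfy
\[
|\mathsf d_t+\mathsf j_x|\le C\delta t^{\beta-1}(P^2+Q^2)+Ct^\beta|g_n|(|P|+|Q|).
\]
At $x=0$ the flux is $t^\beta PQ$ on both sides. With $P_\pm=(P\pm c_iQ)/2$, and up to errors $O(\delta)t^\beta(P^2+Q^2)$,
\[
\mathsf d=c_i^{-2}(m_+P_+^2+m_-P_-^2),\qquad\mathsf j=c_i^{-1}(m_+P_+^2-m_-P_-^2).
\]

\noindent\emph{The boundary terms.} We treat the right shock and omit the index $r$. The left one is symmetric, with $\pi=0$. Let $B_n$ be the sum of the values of $|\partial_t^n(p,u)|$ at the two shocks. We differentiate $u=F(p,\pi)$ $n$ times along the shock, and eliminate the $x$-derivatives by \eqref{acoustic}. On the shock, $\kappa$ and $\dot y$ are functions of $(p,\pi)$. We get
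\[
(1+M)^nP_-=R(1-M)^nP_++O(\delta|P_+|)+O(f_n),
\]
where $f_1=|\dot\pi|$ and $f_2=|\ddot\pi|+\delta(B_1+|\dot\pi|)/t$. Moreover $m_-/m_+=\Lambda^\beta+O(\delta)$. Without the error terms, the outgoing flux $\mathsf j-\dot y\,\mathsf d$ would be
\[
c^{-1}(1-M)\big(1-R^2\Lambda^{\beta+1-2n}\big)m_+P_+^2=c^{-1}(1-M)(1-R^2\Lambda^\nu)\,m_+P_+^2 .
\]
By the choice of $\nu$, there is $c_0>0$ such that, for $\delta$ small,
\[
\mathsf j-\dot y\,\mathsf d\ge c_0t^\beta(P^2+Q^2)-Ct^\beta f_n^2 .
\]

\noindent\emph{Conclusion.} Let $E_n(t)$ be the integral of $\mathsf d$ between the shocks. The boundary term for $n=1$ absorbs the term $B_1$ in $f_2$. So, for $\delta$ small,
\begin{align*}
E_1'&\le\frac{\nu}{2t}E_1+Ct^{1+\nu}|\phi'(x_0)|^2,\\
(E_1+E_2)'&\le\frac\nu{2t}(E_1+E_2)+Ct^{1+\nu}\big(|\phi'(x_0)|^2+t^2|\phi''(x_0)|^2\big).
\end{align*}
Both energies vanish for small $t$. Integrating, we obtain
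\[
t\|\partial_t(p,u)\|_{L^2}^2\le CN_1(t)^2,\qquad t^3\|\partial_t^2(p,u)\|^2_{L^2}\le CN_2(t)^2 .
\]
By \eqref{acoustic}, $\partial_x\partial_t(p,u)$ obeys the second bound too. The Sobolev inequality on an interval of length comparable to $t$, and \eqref{acoustic} again, give $t|\nabla(p,u)|\le C\omega(t)$.

So the oscillation of $(p,u)$ between the shocks is $O(\omega(t))$. By \eqref{F}, the curves $u=F_l(p)$ and $u=F_r(p,\pi)$ are transversal. Hence $(p,u)$ is within $C\omega(t)$ of the middle values of the Riemann problem $(U_l,W(\pi(t)))$. This improves \eqref{boot} when $\eps_0$ is small compared to $\delta$. The solution is therefore global. The bounds on $S$ in \eqref{bounds} follow from the relations on the shocks and \eqref{omega}.

\vskip0.2cm
For a general profile, we replace $\phi$ by a constant on $(0,x_j)$, where $x_j\to0$ lies outside the support of $\phi'$. This gives blocks and does not increase $\omega$. By the uniform bounds and the Arzel\`a--Ascoli theorem, a subsequence of the solutions converges to an entropy solution satisfying \eqref{bounds}. Since $\omega(t)\to0$, the pressure between the shocks has a limit as $t\to0$. So $\bar S$ has one-sided limits at $x=0$, and $\bar U$ has the strong trace property. \qed

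\section{Relative entropy with shifts}\label{sec:shift}

We follow the method of $a$-contraction with shifts \cite{LV,KV,KrupaPW,CKV}. For the Riemann problem of \eqref{euler}, see also \cite{CFL}. We give the proofs in the form needed here. For $U=(v,u,S)$ and $V=(\bar v,\bar u,\bar S)$, set
\begin{gather*}
\eta(U|V)=\tfrac12(u-\bar u)^2+e-\bar e+\bar p(v-\bar v)-\bar\theta(S-\bar S),\\
q(U;V)=(u-\bar u)(p-\bar p),\qquad\Phi(U,V,s)=q(U;V)-s\,\eta(U|V).
\end{gather*}
The pair $(\eta,q)$ is $\bar\theta$ times the relative entropy pair of $-S$. The functions $e$ and $p$ have positive definite Hessians in $(v,S)$, and $e_{vv}=c^2$. So, on compact sets, $\eta$ is comparable to $|U-V|^2$, and
\begin{equation}\label{flux}
|q(U;V)|\le\big(c(V)+C|U-V|\big)\,\eta(U|V).
\end{equation}
Let $U$ be an entropy solution. Let $V(t,x)$ be uniformly Lipschitz in $t$, with $\bar p,\bar u$ Lipschitz in $(t,x)$. A direct computation from \eqref{euler} and \eqref{entropy} gives
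\begin{equation}\label{rel}
\eta(U|V)_t+q(U;V)_x\le-\bar u_x\,p(U|V)+C|\mathcal R||U-V|,\qquad\mathcal R=(\bar v_t-\bar u_x,\ \bar u_t+\bar p_x,\ \bar S_t).
\end{equation}
Here $p(U|V)$ is the remainder in the first order Taylor expansion of $p(v,S)$ at $V$, so $0\le p(U|V)\le C\eta(U|V)$. No $x$-derivative of $\bar S$ or $\bar\theta$ appears. Therefore $V$ may contain a contact.

\begin{lemma}\label{lem:shift}
Fix a forward shock $(V_-^0,V_+^0)$. There are $\lambda_0,\rho>0$ with the following property. For every compact $K\subset\Nu$, every large $\hat\lambda$, and then every small $\alpha>0$, there is $c_0>0$ such that the following holds. For every $U\in\Sw^T$ with values in $K$, there is a Lipschitz function $h$, with $h(0)=0$ and $\lambda_0\le\dot h\le\hat\lambda$, along which the traces of $U$ satisfy
\begin{equation}\label{diss}
\Phi(U_+,V_+,\dot h)-\alpha\,\Phi(U_-,V_-,\dot h)\le-c_0(\dot h-\sigma)^2
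\end{equation}
for almost every $t$ and every forward shock $(V_-,V_+,\sigma)$ with $|V_\pm-V_\pm^0|\le\rho/2$.
\end{lemma}

\begin{proof}
Let $\mathcal H(V_+,s)$ be the state behind the forward shock of speed $s\ge c(V_+)$ running into $V_+$. Set
\[
g(s)=\Phi(\mathcal H(V_+,s),V_-,s),\qquad n(s)=\eta\big(V_+|\mathcal H(V_+,s)\big)/\theta\big(\mathcal H(V_+,s)\big).
\]
Differentiating the Rankine--Hugoniot relation gives the identity of DiPerna \cite{DiP},
\[
g'(s)=\theta(V_-)\big(n(s)-n(\sigma)\big),\qquad g(\sigma)=0 .
\]
In the notation of \eqref{hug}, $n=(u-u_0)^2/\theta+S-S_0$. The first term is a positive multiple of
\[
\frac{p-p_0}p\cdot\frac{p-p_0}{(\gamma-1)p+(\gamma+1)p_0}.
\]
So $n'>0$ for $s>c(V_+)$. Hence, for bounded $s\ge c(V_+)$,
\begin{equation}\label{g}
g(s)\ge c_1(s-\sigma)^2 .
\end{equation}
Here and below $c_1$ denotes positive constants independent of $\alpha$.

Taking $s=c(V_+^0)$ in \eqref{g}, we can choose $\lambda_0>c(V^0_+)$ with $\Phi(V_+^0,V_-^0,\lambda_0)>0$. Let $B$ be the open ball of radius $\rho$ around $V_+^0$. By \eqref{flux}, if $\rho$ is small, then for $U\in\overline B$ and $s\ge\lambda_0$,
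\begin{equation}\label{ball}
c(U)<\lambda_0,\qquad\Phi(U,V_-,\lambda_0)\ge c_1,\qquad\Phi(U,V_+,s)\le-c_1|U-V_+|^2 .
\end{equation}
For $\hat\lambda$ large, the last inequality also holds for $s=\hat\lambda$ and all $U\in K$.

Let $\lambda(U)=\lambda_0$ on $B$ and $\lambda(U)=\hat\lambda$ elsewhere. Define $h_j$ by $h_j(0)=0$ and by requiring $\dot h_j$ to be the average of $\lambda(U(t,\cdot))$ over $(h_j-1/j,h_j+1/j)$. A subsequence converges uniformly to some $h$. By the strong trace property, for almost every $t$, $\dot h=\lambda_0$ if both traces lie in $B$, and $\dot h=\hat\lambda$ if both lie outside $\overline B$. Also, for almost every $t$, either $U_-=U_+$ or $(U_-,U_+,\dot h)$ satisfies the Rankine--Hugoniot and entropy conditions \cite{LV}. In the second case $U_-=\mathcal H(U_+,\dot h)$ and $c(U_-)>\lambda_0$, so $U_-\notin\overline B$.

It follows that $\dot h=\hat\lambda$ whenever $U_+\notin\overline B$. So in all cases
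\[
\Phi(U_+,V_+,\dot h)\le-c_1|U_+-V_+|^2 .
\]
If $U_+\notin B$, this is at most $-c_1\rho^2/4$, and \eqref{diss} holds for small $\alpha$. If $U_-=U_+\in B$, then $\dot h=\lambda_0$, and \eqref{diss} follows from \eqref{ball}. In the remaining case, $U_+\in B$ and $|U_--\mathcal H(V_+,\dot h)|\le C|U_+-V_+|$. Since $\Phi(\cdot,V_-,\dot h)$ vanishes to second order at $V_-$, \eqref{g} gives
\[
\Phi(U_-,V_-,\dot h)\ge\tfrac12c_1(\dot h-\sigma)^2-C|U_+-V_+|^2 .
\]
Again \eqref{diss} follows for small $\alpha$.
\end{proof}

The same statement holds for backward shocks, by the symmetry $(x,u)\mapsto(-x,-u)$.

\begin{proof}[Proof of Proposition \ref{prop:stab}]
For $\eps_0$ small, the shocks of $\bar U$ stay within $\rho/2$ of those of the Riemann solution. Lemma \ref{lem:shift} gives curves $x=-h_l(t)$ and $x=h_r(t)$, with common constants $\alpha$ and $\hat\lambda$. We take $\hat\lambda$ so large that $|q|\le\hat\lambda\eta$ for all the states involved. Put $d_i=h_i-y_i$.

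We define $V$ by moving the shocks of $\bar U$ onto these curves:
\[
V(t,x)=\bar U\Big(t,\frac{y_r}{h_r}x\Big)\quad\text{for }0<x<h_r,\qquad V(t,x)=\bar U(t,x-d_r)\quad\text{for }x>h_r,
\]
and similarly for $x<0$. Both $h_i$ and $y_i$ are comparable to $t$. Between the curves, the residual in \eqref{rel} satisfies
\[
|\mathcal R|\le C\big(|\dot d_i|+|d_i|/t\big)\big(|x\bar S'|/t+|\partial_x(\bar p,\bar u)|\big),
\]
where the derivatives of $\bar U$ are taken at the corresponding point. For $x>h_r$ we have $|\mathcal R|\le|\dot d_r||\partial_xU^+|$, and $\int_{y_r}^\infty|\partial_xU^+|^2dx\le CN_1(t)^2/t$. By \eqref{bounds} and \eqref{omega},
\[
\|\mathcal R(t)\|_{L^2}\le C\omega(t)\,t^{-1/2}\sum_i\big(|\dot d_i|+|d_i|/t\big).
\]
The $x$-derivative of the velocity of $V$ is bounded by $C\omega(t)/t$ in each region.

Let $E(t)$ be the integral of $\eta(U|V)$ over $|x|<L-\hat\lambda t$, with weight $\alpha$ between the curves and weight $1$ outside. The curves stay in $\Delta$, and the sides of $\Delta$ contribute nonpositive terms. Integrating \eqref{rel} over each region, and using the strong traces and \eqref{diss}, we find
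\[
E'\le-c_0\sum_i\dot d_i^2+C\frac\omega tE+C\omega\Big(\frac Et\Big)^{1/2}\sum_i\Big(|\dot d_i|+\frac{|d_i|}t\Big)
\]
in the sense of distributions. Since $(d^2/t)'\le2\dot d^2-d^2/(2t^2)$, the function $\mathcal F=E+\frac{c_0}4\sum_id_i^2/t$ satisfies
\begin{equation}\label{gron}
\mathcal F'\le C\,\frac{\omega(t)}t\,\mathcal F .
\end{equation}

For (i), we first apply \eqref{rel} with $V=\bar U$ in trapezoids which avoid the origin. This gives $U=\bar U$ in $\Delta\cap\{|x|>\hat\lambda t\}$. Since $U^+$ has bounded variation and $|d_r|\le Ct$, we get $\mathcal F(t)\le Ct$. Since $\omega(t)\to0$, \eqref{gron} shows that $t^{-1/2}\mathcal F$ is nonincreasing for small $t$. So $\mathcal F=0$ for small $t$, and then for all $t<T$. This means that $d_i=0$ and $U=\bar U$.

For (ii), $\omega(t)\le Ct^{\nu/4}$ near $0$, so $\omega/t$ is integrable on $(0,T)$. Hence $\mathcal F\le C\|U(0)-\bar U(0)\|_{L^2(-L,L)}^2$. So $U-V\to0$ in $L^2(\Delta)$ and $d_i\to0$ uniformly. The second fact gives $V\to\bar U$ in $L^2(\Delta)$.
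\end{proof}

The same argument gives the local uniqueness used in the proof of Theorem \ref{theo}.

\begin{lemma}\label{lem:local}
Let $U,\bar U\in\Sw^T$ have the same initial value near $x=0$. Assume that near $(0,0)$ one of the following holds:
\begin{itemize}
\item[(a)] $\bar p,\bar u$ are Lipschitz and $\bar S$ does not depend on $t$;
\item[(b)] $\bar U$ consists of two Lipschitz solutions separated by a shock;
\item[(c)] $\bar U$ is a Riemann solution made of a shock, a contact and a rarefaction.
\end{itemize}
Then $U=\bar U$ near $(0,0)$.
\end{lemma}

\begin{proof}
In case (a), apply \eqref{rel} with $V=\bar U$ and Gronwall's inequality. In the other cases, let $h$ be given by Lemma \ref{lem:shift}, and let $d$ be its difference with the position of the shock. We use the weight $\alpha$ behind $h$. In case (b), take $V=\bar U(t,x-d)$. Then $|\mathcal R|\le C|\dot d|$, and $E'+\frac{c_0}2\dot d^2\le CE$. In case (c), let $V$ be the Riemann solution with only its shock moved to $h$. This is possible because $\dot h$ has the sign of the shock speed. Then $\mathcal R=0$, and $\bar u_x\ge0$ in the rarefaction, so $E'+c_0\dot d^2\le0$. In both cases $E(0)=0$, so $E=0$ and $d=0$.
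\end{proof}

\section{Proof of Proposition \ref{main_prop}}\label{sec:amp}

In this section, the quantities $c_i,\sigma_i,M_i,\Lambda_i,k_i,R_i,\mathbf C$ and $\mathbf M$ refer to the Riemann problem $(U_l,W(b))$. We set
\[
\mu=\frac{\sigma_r+c^+(b)}{1+M_r},\qquad\mathcal T=-\frac{c_r\,\partial_\pi F_r}{1+k_r}.
\]
By \eqref{F}, $\mathcal T>0$. A weak wave starting from $x=\mu t$ crosses the right shock with the factor $\mathcal T$, and reaches the contact at time $t$.

For a word $w=(i_1,\dots,i_n)$ in the letters $l,r$, with $n\geq0$, define
\[
\mu_w=\frac\mu{\Lambda_{i_1}\cdots\Lambda_{i_n}},\qquad\Gamma_w=\mathbf C_{l\,i_1}R_{i_1}\mathbf C_{i_1i_2}R_{i_2}\cdots R_{i_n}\mathbf C_{i_nr},
\]
with $\Gamma_\emptyset=\mathbf C_{lr}$. The word lists the round trips of an echo, beginning with the last one. The sum of $|\Gamma_w|$ over the words of length $n$ is $\sum_j(\mathbf M^n)_{lj}|\mathbf C_{jr}|$. The matrix $\mathbf M$ has positive entries and spectral radius larger than one. By the Perron--Frobenius theorem,
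\begin{equation}\label{div}
\Gamma(T):=\sum_{w:\ \mu_wT\ge2}|\Gamma_w|\longrightarrow\infty\qquad\text{as }T\to\infty .
\end{equation}

Fix a large $T$, and a smooth $\chi\ge0$ supported in $(1,2)$ with $\int\chi=1$. We take the blocks
\begin{equation}\label{block}
\phi_a(x)=b+a\int_0^x\Big[\zeta(z)+\chi(z)\,G\Big(\frac{\exp z}a\Big)\Big]dz .
\end{equation}
The function $\zeta\in C_c^\infty(0,\infty)$ is nonnegative, with $\int\zeta\le1$. Its role is to separate the echoes. The function $G\ge0$ is smooth and $1$-periodic, has mean $1$, and is supported within distance $\epsilon$ of $\ZZ$. We choose $\zeta$ in Step 3 and $\epsilon$ in Step 4. The parameter $a$ is chosen last, and the constants in $O(\cdot)$ in Steps 1 and 2 may depend on $T,\zeta$ and $G$. We have
\[
\phi_a=b+a\psi+O(a^2),\qquad\phi_a'=O(a),\qquad\phi_a''=O(1),\qquad\text{where }\psi(x)=\int_0^x(\zeta+\chi).
\]
So the size of $\phi_a$ is $O(a)$, and $\TV(\phi_a)\le3a$ for small $a$. Proposition \ref{prop:exist} gives a piecewise smooth solution. Between the shocks, it coincides with the Riemann solution up to a time $t_0>0$ independent of $a$. We work on a bounded time interval, long enough for the characteristics which leave the contact before time $T$ to reach the shocks.

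\vskip0.2cm
\noindent\textbf{Step 1: the derivatives.} Let $m$ be the supremum of $|\nabla(p,u)|+|S'|$ between the shocks. By \eqref{bounds}, $m=O(a^{1/2})$. The states differ from those of the Riemann solution by $O(m+a)$. By \eqref{acoustic}, the functions $Z_\pm=(p_t\pm cu_t)/2$ satisfy
\[
(\partial_t\pm c\,\partial_x)Z_\pm=O(m^2).
\]
Let $I_i(t)$ and $O_i(t)$ be the incoming and outgoing values of $Z_\pm$ on the side $i$ of the contact.

Follow backward the characteristic which reaches the contact from the side $i$ at time $t$, reflect it at the shock, and continue to the contact. Call $\tau_i(t)$ the time obtained. For $i=r$ we can also continue through the shock to the initial line. Call $X(t)$ the point obtained. Differentiating the conditions on the contact and on the shocks, as in Section \ref{sec:energy}, we get, up to errors $O((m+a)^2)$,
\[
O(t)=\mathbf CI(t),\qquad I_i(t)=R_i\Lambda_i^{-1}O_i(\tau_i(t))+\mathbf 1_{\{i=r\}}\,\mathcal T\mu\,\phi_a'(X(t)).
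\]
After a bounded number of reflections, a backward characteristic reaches times smaller than $t_0$, where $Z_\pm=0$. Also $S'$ is bounded by the values of $Z_\pm$ and $\dot\pi$ on the shocks. So $m\le C(a+m^2)$, which gives $m=O(a)$. Iterating the two relations, we find for $t\le T$
\begin{equation}\label{echo}
O_l(t)=\mathcal T\sum_w\Gamma_w\,\mu_w\,\phi_a'(X_w(t))+O(a^2),\qquad X_w=X\circ\tau_{i_n}\circ\dots\circ\tau_{i_1}.
\end{equation}
The number of nonzero terms is bounded independently of $a$ and $\epsilon$.

On the left shock, $S$ is a function of $p$ with positive derivative. The derivative of $p$ along this shock is $(1+R_l)(1-M_l)O_l+O(a^2)$, where $O_l$ is taken at the time when the incident characteristic left the contact. Hence there is $L$, independent of $a$, such that
\begin{equation}\label{deposit}
\TV\big(\bar S_a;(-L,-1/L)\big)\ge c_0\int_0^T|O_l(t)|\,dt-O(a^2).
\end{equation}
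The constant $c_0>0$ depends only on the Riemann problem.

\vskip0.2cm
\noindent\textbf{Step 2: the travel times.} Since $m=O(a)$, the functions $p-p_*$ and $u-u_*$ satisfy the linearization of \eqref{acoustic} and of the boundary conditions, with data $a\psi$, up to errors $O(a^2)$. The shocks are displaced by $O(a)$, which changes the boundary values by $O(a^2)$. Integrating along a bounded number of straight characteristics, we get
\[
p=p_*+ap_1+O(a^2),\qquad S=S_i^*+aS_1(x)+O(a^2),\qquad y_i=\sigma_it+ay_{i,1}(t)+O(a^2).
\]
Here $p_1,S_1,y_{i,1}$ solve the linearized problem with data $\psi$. They are smooth on each side of the contact and linear in $\psi$. We insert these expansions in the equations of the characteristics, and find
\[
\log\tau_i(t)=\log(t/\Lambda_i)+aD_i(t)+O(a^2),\qquad\log X(t)=\log(\mu t)+aD_0(t)+O(a^2),
\]
with smooth functions $D_l,D_r,D_0$ which are linear in $\psi$. Writing $t_{(j)}=t/(\Lambda_{i_1}\cdots\Lambda_{i_j})$, we obtain
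\begin{equation}\label{delay}
X_w(t)=\mu_wt\big(1+a\,\xi_w(t)\big)+O(a^2),\qquad\xi_w(t)=\sum_{j=1}^nD_{i_j}(t_{(j-1)})+D_0(t_{(n)}).
\end{equation}
By \eqref{block}, \eqref{echo} and \eqref{delay},
\begin{equation}\label{sum}
\frac{O_l(t)}{a\mathcal T}=Y(t)+\sum_{w\in\mathcal W}\Gamma_w\,\mu_w\,\chi(\mu_wt)\,G(\vartheta_w(t))+O(a).
\end{equation}
Here $\mathcal W$ is the finite set of words with $\mu_wT>1$, the function $Y(t)=\sum_w\Gamma_w\mu_w\zeta(\mu_wt)$ is bounded and does not depend on $a$ or $\epsilon$, and
\[
\vartheta_w(t)=\exp(\mu_wt)\Big(\frac1a+\mu_wt\,\xi_w(t)\Big).
\]

\vskip0.2cm
\noindent\textbf{Step 3: separation of the echoes.} If $\mu_w=\mu_{w'}$, the difference $\vartheta_w-\vartheta_{w'}$ does not depend on $a$. We claim that $\zeta$ can be chosen so that, for all distinct $w,w'\in\mathcal W$ with $\mu_w=\mu_{w'}$,
\begin{equation}\label{sep}
\vartheta_w(t)-\vartheta_{w'}(t)\notin\ZZ\qquad\text{for almost every }t\in[1/\mu,T].
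\end{equation}

Fix such a pair and a time $t$. We first show that the linear functional $\psi\mapsto\xi_w(t)-\xi_{w'}(t)$ is nonzero for some $\psi$ with $0\le\psi'\in C_c^\infty(0,\infty)$. Since $\Lambda_i>1$, neither word is an initial segment of the other. Let $j$ be the first position where they differ, say $i_j=r$ and $i_j'=l$. Put $t_*=t_{(j-1)}$. In \eqref{delay}, the first $j-1$ terms and the term $D_0$ are the same for both words.

For small $\delta$, let $\psi$ increase from $0$ to $1$ on the interval $[(1-\delta)\mu t_*,\mu t_*]$. The resulting linear wave first reaches the contact at time $(1-\delta)t_*$. The round trips in positions after $j$ end before that time. They do not meet the wave, so their terms vanish. Thus
\[
\xi_w(t)-\xi_{w'}(t)=D_r(t_*)-D_l(t_*).
\]
Up to time $t_*$ the linear solution is bounded independently of $\delta$. The left round trip ending at $t_*$ meets it only during a time $O(\delta)$. So $D_l(t_*)=O(\delta)$.

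On the right round trip ending at $t_*$, the displacement of the shock and the perturbation of the outgoing leg contribute $O(\delta)$. But the return leg travels together with the wave. Along it, $p_1=\mathcal T$ and $S_1=0$, except during a time $O(\delta)$. If the speed on the return leg is $c$, the departure time is $(1-M_r)\,c\,t_*/(c+\sigma_r)$. Therefore
\[
D_r(t_*)=\frac{\sigma_r}{c_r(c_r+\sigma_r)}\,\partial_pc\;\mathcal T+O(\delta).
\]
Since $\partial_pc>0$, the functional is nonzero for small $\delta$.

By continuity in $t$ and compactness, there are finitely many nonnegative functions $\zeta_1,\dots,\zeta_N\in C_c^\infty(0,\infty)$ such that, for each pair and each $t\in[1/\mu,T]$, the functional is nonzero for one of the choices $\psi'=\zeta_k$. Take $\zeta=\sum s_k\zeta_k$. For each pair and each $t$, $\vartheta_w(t)-\vartheta_{w'}(t)$ is a nonconstant affine function of $s\in\RR^N$. So it is an integer only for a null set of $s$. By Fubini's theorem, \eqref{sep} holds for almost every $s$. We fix such an $s$ with small positive entries.

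\vskip0.2cm
\noindent\textbf{Step 4: conclusion.} Let $\mathcal E_w$ be the set of $t\in[1/\mu,T]$ for which $\vartheta_w(t)$ is within $\epsilon$ of $\ZZ$. Consider the measure
\[
dm_w=\mu_w\,\chi(\mu_wt)\,G(\vartheta_w(t))\,dt\qquad\text{on }[0,T].
\]
It is carried by $\mathcal E_w$. As $a\to0$, the phase $\vartheta_w$ becomes equidistributed modulo $1$ on every interval. Hence $\limsup|\mathcal E_w|\le2\epsilon T$, and the mass of $m_w$ tends to $1$ if $\mu_wT\ge2$.

We now bound $m_w(\mathcal E_{w'})$ for $w'\ne w$. Suppose first that $\mu_w\ne\mu_{w'}$. For integers $(n,n')\ne(0,0)$, the derivative of $n\exp(\mu_wt)+n'\exp(\mu_{w'}t)$ has at most one zero. By Weyl's criterion, $(\vartheta_w,\vartheta_{w'})$ becomes equidistributed on the torus, on every interval. So $\limsup_{a\to0}m_w(\mathcal E_{w'})\le2\epsilon$.

Suppose now that $\mu_w=\mu_{w'}$. Then $\mathcal E_w\cap\mathcal E_{w'}$ lies in the set where $\vartheta_w-\vartheta_{w'}$ is within $2\epsilon$ of $\ZZ$. This set does not depend on $a$, and by \eqref{sep} its measure tends to zero with $\epsilon$. As $a\to0$, its $m_w$-measure tends to the integral of $\mu_w\chi(\mu_wt)$ over it. So in both cases
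\[
\lim_{\epsilon\to0}\ \limsup_{a\to0}\ m_w(\mathcal E_{w'})=0 .
\]

We integrate the absolute value of \eqref{sum} over the disjoint sets $\mathcal E_w\setminus\bigcup_{w'\ne w}\mathcal E_{w'}$. On each of them only one term of the sum is present. The contribution of $Y$ tends to zero with $\epsilon$. Therefore, for $\epsilon$ small enough,
\[
\liminf_{a\to0}\frac1a\int_0^T|O_l(t)|\,dt\ge\frac{\mathcal T}2\,\Gamma(T).
\]
By \eqref{deposit} and $\TV(\phi_a)\le3a$, we have for all small $a$
\[
\TV\big(\bar S_a;(-L,-1/L)\big)\ge\frac{c_0\mathcal T}7\,\Gamma(T)\,\TV(\phi_a).
\]
By \eqref{div}, the factor exceeds $A$ if $T$ was chosen large enough. \qed

\appendix
\section{Proof of Lemma \ref{lem:gamma}}

Let $z=p_0/p\in(0,1)$. From \eqref{hug} and \eqref{coef},
\[
M^2=\frac{(\gamma-1)+(\gamma+1)z}{2\gamma},\qquad k=\frac f{2M},\qquad f=1+\frac{2\gamma z}{(\gamma+1)+(\gamma-1)z}\in[1,2].
\]
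In particular $k\ge1/2$. So $|R|>1/\sqrt2$ if and only if $k>3+2\sqrt2$. As $z\to0$ we have $k^2\to\gamma/(2(\gamma-1))$. This limit exceeds $(3+2\sqrt2)^2$ exactly when $\gamma<\gamma_*$.

\vskip0.2cm
\noindent(i) Let $\gamma<\gamma_*$. Take $p_*=1$, $u_*=0$, $p_l=p_r$ small, and $v_l/v_r=(3+2\sqrt2)^2$, and define $u_l,u_r$ by \eqref{hug}. Then $\varrho=1/\sqrt2$ and $|R_l|=|R_r|>1/\sqrt2$. By \eqref{radius}, the Riemann problem is amplifying.

Let $\gamma\ge\gamma_*$. If $\gamma>9/7$, then $k\le1/M<3$. If $\gamma\le9/7$, then
\[
f^2\le1+8z\le1+\frac{\gamma+1}{\gamma-1}z,\qquad\text{so}\qquad k^2\le\frac\gamma{2(\gamma-1)}.
\]
In both cases $|R|\le1/\sqrt2$ for every shock. Since $|\varrho|+\sqrt{1-\varrho^2}\le\sqrt2$, no Riemann problem is amplifying.

\vskip0.2cm
\noindent(ii) Take $v_m=1$, $u_m=0$, $u_l=1$ and $u_r=-3$. Put $\iota=(\gamma-1)/(\gamma+1)$. As $p_m\to0$, the states behind the two shocks converge to
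\[
v_i=\iota,\qquad p_i=\tfrac12(\gamma+1)u_i^2,
\]
and the integral in \eqref{strong} tends to zero. It is therefore enough to show that this limiting pair is amplifying for $\gamma$ close to one.

Write $p_*=P/\iota$. By \eqref{hug}, $P$ is determined by
\[
\sum_{i=l,r}(P-\iota p_i)\Big(\frac2{(\gamma+1)(P+\iota^2p_i)}\Big)^{1/2}=u_l-u_r=4 .
\]
So $P\to4$ as $\gamma\to1$, and the solution contains two shocks. For these shocks $z_i=\iota p_i/P\to0$. Hence $M_i\to0$ and $|R_i|\to1$. The middle volumes are
\[
v_i^*=\iota\,\frac{\iota+z_i}{1+\iota z_i}=\iota^2\Big(1+\frac{u_i^2}4+o(1)\Big).
\]
Thus $c_r/c_l\to\sqrt{5/13}$, and $|\varrho|$ has a limit in $(0,1)$. By \eqref{radius}, the spectral radius of $\mathbf M$ tends to a number larger than one. \qed

\end{document}
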